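# Rota's basis conjecture holds for all but a linear number of elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ disjoint bases of a rank-$n$ matroid, we find $n$ disjoint rainbow independent sets containing all but at most $60n$ of the $n^2$ elements. The best previous bound on the number of uncovered elements was $O(n^{9/5}\log^{1/5}n)$. More generally, if two matroids of rank at most $r$ on the same ground set can each be partitioned into $k$ independent sets, then $k$ common independent sets cover all but at most $120r$ elements, for every $k$. In Rota's setting we deduce that $n+O(\sqrt n)$ rainbow bases cover all elements, and that there are $n-O(n^{2/3}\log n)$ disjoint rainbow bases.

## 1. Introduction

A *Rota instance* is a rank-$n$ matroid $M$ whose ground set $E$ is the disjoint union of bases $B_1,\dots,B_n$. The elements of $B_c$ have *colour* $c$, and a set is *rainbow* if its colours are distinct. Rota conjectured that $E$ can always be partitioned into $n$ rainbow bases [9].

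### Previous results

- Pokrovskiy [14] found $n-o(n)$ disjoint rainbow independent sets of size $n-o(n)$. His proof leaves $O(n^2/\sqrt{\log n})$ elements uncovered.
- Montgomery and Sauermann [13] found $(1-o(1))n$ disjoint rainbow bases, improving the bound $(1/2-o(1))n$ of Bucić, Kwan, Pokrovskiy and Sudakov [5]. They also covered $E$ by $(1+o(1))n$ rainbow bases.
- Arndt, Moseley, Pruhs, Swamy and Zlatin [3] improved the covering bound to $n+O(n^{4/5}\log^{1/5}n)$. The $n$ largest classes of their partition miss $O(n^{9/5}\log^{1/5}n)$ elements.

To our knowledge, these are the best bounds for general matroids. For vector spaces of characteristic zero, Ercan [7, Corollary 10] obtains $n$ disjoint rainbow independent sets missing $O(n^{1.52})$ elements.

### New results

**Theorem 1.** *Every Rota instance has $n$ disjoint rainbow independent sets of total size at least $n^2-60n$. Moreover, these sets extend to a partition of $E$ into $n$ bases.*

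So, for every $t>0$, at least $n-60n/t$ of the sets have size greater than $n-t$. In Pokrovskiy's theorem, the size $n-o(n)$ can therefore be replaced by $n-t(n)$ for any function $t(n)\to\infty$.

Theorem 1 comes from a result about two arbitrary matroids. Call a set *$k$-partitionable* if it is a union of $k$ independent sets.

**Theorem 2.** *Let $M_1,M_2$ be matroids of rank at most $r$ on a set $E$ that is $k$-partitionable in both. Then some $k$ disjoint common independent sets cover all but at most $120r$ elements of $E$.*

Linear dependence on $r$ is necessary already for $k=2$, by a standard example. Take the graphic matroid of $K_4$ and the partition matroid of its three perfect matchings. The common bases are the stars, and any two stars intersect. Direct sums of this example force $r/3$ uncovered elements.

We also improve the covering and packing bounds.

**Theorem 3.** *Every Rota instance can be covered by $n+O(\sqrt n)$ rainbow bases.*

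**Theorem 4.** *Every Rota instance has $n-O(n^{2/3}\log n)$ disjoint rainbow bases.*

We have not optimised the constants. Rota's conjecture itself remains open.

### Method and credit

We repeatedly remove one basis from each of two matroids, keeping each remainder exactly a union of bases. The tight rank inequalities divide a remainder into at most $r$ blocks, and the number of blocks never decreases. The key step chooses the two bases so that they differ in at most $60$ elements per newly created block. The errors then telescope.

Counting tight sets is familiar from iterated rounding [11]. Peeling from the uniform fractional point is used in [3], and our polytope $Q$ appears for $k=2$ in [4]. We round bit by bit as in [12], using the necklace parametrisation of the sphere [2] and a variant of the Borsuk–Ulam theorem in the spirit of Ky Fan [8].

Theorem 3 follows the plan of [13], which is to spread out the leftover elements and then apply [1]. Theorem 4 combines the cascades of [5] with a random reservoir, as in [13] (see also [6]).

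### Standard tools

We write $\operatorname{rk}$ for rank, $\operatorname{span}$ for closure, and $x(A)=\sum_{e\in A}x_e$. See [15] for (F1)–(F4) and [10] for (F6).

**(F1)** The convex hull of the bases of $M$ is
$$P(M)=\{x\ge 0:\ x(A)\le \operatorname{rk}A\text{ for all }A,\ \ x(E)=\operatorname{rk}E\}.$$
The intersection of two such polytopes has integral vertices.

**(F2)** The $k$-partitionable sets form a matroid, the $k$-fold union. In it, $A$ has rank $\min_F(k\operatorname{rk}F+|A\setminus F|)$, where $F$ ranges over the flats of $M$. In particular, $A$ is $k$-partitionable if and only if $|T|\le k\operatorname{rk}T$ for all $T\subseteq A$.

**(F3)** The largest common independent set of two matroids on $E$ has size $\min_A(\operatorname{rk}_1A+\operatorname{rk}_2(E\setminus A))$.

**(F4)** If $J,J'$ are disjoint bases and $e\in J$, then some $f\in J'$ makes both $J-e+f$ and $J'-f+e$ bases.

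**(F5)** (Aharoni and Berger [1].) A set that is $s$-partitionable in each of two matroids is a union of $2s$ common independent sets.

**(F6)** (Borsuk–Ulam.) Every continuous odd map $S^m\to\mathbb R^m$ has a zero.

## 2. Blocks and gain

Let $x\in P=P(M)$. A set $A$ is *tight* if $x(A)=\operatorname{rk}A$. By submodularity, tight sets are closed under union and intersection. If $A$ is tight, then so is $A\cap\operatorname{supp}x$.

Call two elements of $\operatorname{supp}x$ equivalent if every tight set contains both or neither. The equivalence classes are the *blocks* of $x$, and $b(x)$ is their number. A vector is *$x$-neutral* if it vanishes outside $\operatorname{supp}x$ and sums to zero on every block of $x$.

**Lemma 5.** *Let $x\in P$.*

(a) *For every block $U$, the number $x(U)$ is a positive integer. Hence $b(x)\le\operatorname{rk}E$. The singleton blocks are exactly the elements with $x_e=1$.*

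(b) *Suppose $x'$ lies in the smallest face of $P$ containing $x$. Then every block of $x'$ lies in a block of $x$, and $x'(U)=x(U)$ for every block $U$ of $x$. Hence $b(x')\ge b(x)$.*

(c) *If $v$ is $x$-neutral, then $x\pm\varepsilon v\in P$ for all small $\varepsilon>0$.*

*Proof.* Take $e\in U$. Let $A$ be the smallest tight set containing $e$, and let $A'$ be the union of the tight subsets of $A-e$. Then $U=A\setminus A'$, so $x(U)=\operatorname{rk}A-\operatorname{rk}A'$. Also $x_e\le1$, and $\{e\}$ is tight if $x_e=1$. This proves (a).

In (b), every set tight for $x$ is tight for $x'$, and $\operatorname{supp}x'\subseteq\operatorname{supp}x$. The claims follow, using $U=A\setminus A'$.

In (c), $v$ preserves every defining constraint of $P$ that holds with equality at $x$. ∎

Call $M$ *$k$-balanced* if its ground set is a disjoint union of $k$ bases. Then $\mathbf 1/k\in P$, and we put $\beta(M)=b(\mathbf 1/k)$. For $k\ge2$, define
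$$\bar x=\frac{\mathbf 1-x}{k-1},\qquad Q=\{x\in P:\bar x\in P\},\qquad \gamma(x)=b(\bar x)-\beta(M)\quad(x\in Q).$$
We call $\gamma(x)$ the *gain* of $x$.

The point $\mathbf 1/k$ is a proper convex combination of $x$ and $\bar x$, so both lie in the smallest face of $P$ containing it. By Lemma 5(b), $\gamma\ge0$. The same lemma shows that
$$\gamma(x')\ge\gamma(x)\quad\text{whenever $x'$ lies in the smallest face of $Q$ containing $x$.}\tag{1}$$

By (F2), the base polytope of the $(k-1)$-fold union is $\{z\in(k-1)P:z\le\mathbf 1\}$. Thus $Q$ is the intersection of $P$ with the base polytope of the dual of that union. By (F1), every vertex of $Q$ is the indicator vector of a basis $C$ for which $M\setminus C$ is $(k-1)$-balanced, of the same rank as $M$. For such a basis,
$$\gamma(\mathbf 1_C)=\beta(M\setminus C)-\beta(M).\tag{2}$$

For $x\in Q$, let $T(x)$ be the linear space of vectors $v$ such that $x\pm\varepsilon v\in Q$ for some $\varepsilon>0$.

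**Lemma 6.** *Let $x\in Q$, and let $V$ be a linear space of $x$-neutral vectors. Then $V\cap T(x)$ has codimension at most $\gamma(x)$ in $V$.*

*Proof.* Every $v\in V$ vanishes where $x_e=1$, so it is supported on $\operatorname{supp}\bar x$. By Lemma 5(c), $v\in T(x)$ provided that $v$ sums to zero on each of the $b(\bar x)$ blocks of $\bar x$.

Let $U$ be a block of $\mathbf 1/k$. By Lemma 5(b), $v(U)=0$ holds automatically, and $U\cap\operatorname{supp}\bar x$ is a nonempty union of blocks of $\bar x$. So one condition is redundant for each of the $\beta(M)$ choices of $U$. ∎

## 3. A topological lemma

**Lemma 7.** *Let $K=-K$ be a nonempty polytope in a Euclidean space $V$, and let $d:S^m\to V$ be continuous and odd. Then for some $z\in S^m$, one of the following holds:*

(i) *$d(z)\in K$;*

(ii) *for some $\theta\in[0,1)$, the point $\theta d(z)$ lies in a face of $K$ whose codimension in $V$ exceeds $m$.*

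*Proof.* Let $W$ be the linear span of $K$, and let $c$ be its codimension. If $c>m$, then (ii) holds with $\theta=0$ and the face $K$. Suppose $c\le m$.

For each nonempty proper face $G$ of $K$, let $b_G$ be its barycentre. Choose signs $\epsilon_G\in\{\pm1\}$ with $\epsilon_{-G}=-\epsilon_G$. By taking cones over the barycentric subdivision of the relative boundary of $K$, we can write each $v\in W$ uniquely as
$$v=\sum_G\mu_G(v)\,b_G,$$
where $\mu_G(v)\ge0$ and the faces with $\mu_G(v)>0$ form a chain. The functions $\mu_G$ are continuous, and $\mu_{-G}(-v)=\mu_G(v)$. Hence the functions
$$\psi_j(v)=\sum_{\operatorname{codim}_VG=j}\epsilon_G\,\mu_G(v)\qquad(c<j\le m)$$
are continuous and odd.

Apply (F6) to the following $m$ functions of $z$: the $c$ coordinates of the projection of $d(z)$ to $W^\perp$, and the values of the $\psi_j$ at its projection to $W$. We obtain $v=d(z)\in W$ with every $\psi_j(v)=0$.

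A chain has at most one face of each dimension. So every face with $\mu_G(v)>0$ has codimension greater than $m$. Put $\mu=\sum_G\mu_G(v)$. If $\mu\le1$, then $v\in K$. Otherwise $v/\mu$ lies in the largest face of the chain, and (ii) holds. ∎

## 4. Removing two nearly equal bases

**Proposition 8.** *Let $k\ge2$, and let $M_1,M_2$ be $k$-balanced matroids on $E$. There are bases $C_i$ of $M_i$ such that each $M_i\setminus C_i$ is $(k-1)$-balanced and*
$$|C_1\triangle C_2|\le60\sum_{i=1}^2\big(\beta(M_i\setminus C_i)-\beta(M_i)\big).$$

*Proof.* Apply Section 2 to $M=M_1\oplus M_2$ on $\Omega=E\times\{1,2\}$. Every block lies in one of the two copies of $E$, and $\beta$ is additive over the two summands. For $x\in\mathbb R^\Omega$, put
$$\Delta(x)=\sum_{e\in E}|x_{(e,1)}-x_{(e,2)}|.$$
By (2), it suffices to find a vertex $x^*$ of $Q$ with $\Delta(x^*)\le60\gamma(x^*)$.

**Step 1: an extremal point.** The hyperplanes $x_{(e,1)}=x_{(e,2)}$ subdivide $Q$ into cells on which $\Delta$ is affine. For any $x\in Q$, the smallest cell containing $x$ has a vertex at which $\Delta$ is no larger. By (1), the gain at that vertex is no smaller. Therefore $\Delta-30\gamma$ attains its minimum over $Q$ at a vertex $x^\circ$ of the subdivision.

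Put $a=\gamma(x^\circ)$ and $\Delta_0=\Delta(x^\circ)$. Minimality says that
$$30\gamma(x)\le\Delta(x)-\Delta_0+30a\qquad\text{for all }x\in Q.\tag{3}$$
Taking $x=\mathbf 1/k$ gives $\Delta_0\le30a$.

Suppose $x^\circ$ has $f$ fractional coordinates, forming $g$ blocks. The space of $x^\circ$-neutral vectors has dimension $f-g$. Impose two further requirements on a vector $v$ in this space:

- $v\in T(x^\circ)$, which is at most $a$ linear conditions by Lemma 6;
- $v_{(e,1)}=v_{(e,2)}$ whenever $x^\circ_{(e,1)}=x^\circ_{(e,2)}$, which is at most $f/2$ conditions, since $v$ vanishes at integral coordinates.

As $x^\circ$ is a vertex of the subdivision, only $v=0$ meets both requirements. Hence $f-g\le a+f/2$, that is, $f-2g\le2a$. Since $|U|\le3(|U|-2)$ when $|U|\ge3$, at most $6a$ coordinates lie in blocks of size at least three.

Call the two-element blocks of $x^\circ$ *pairs*. Let $\Phi$ be the smallest face of $Q$ containing $x^\circ$. Every point of $\Phi$ sums to $1$ on every pair.

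**Step 2: the rounding claim.** Let $\delta\in\{1,\frac12,\frac14,\dots\}$. A *$\delta$-approximation* $(x,u)$ consists of a point $x\in\Phi$ and a vector $u\in([0,1]\cap\delta\mathbb Z)^\Omega$ that sums to $1$ on every pair and is integral outside the pairs. Its *cost* is
$$\operatorname{cost}(x,u)=\Delta(u)+\|x-u\|_1.$$
By the triangle inequality, the cost is at least $\Delta(x)$.

*Claim. For every such $\delta$, there is a $\delta$-approximation of cost at most $\Delta_0+6a+\frac12+24a\delta$.*

The claim implies the proposition. Take $\delta=1$. Since $u$ is a $0/1$ vector, the function $y\mapsto\|y-u\|_1$ is affine on $\Phi$. So some vertex $x^*$ of $\Phi$ has $\|x^*-u\|_1\le\|x-u\|_1$. Then
$$\Delta(x^*)\le\operatorname{cost}(x,u)\le\Delta_0+30a+\tfrac12\le60a+\tfrac12.$$
The left side is an integer, and $\gamma(x^*)\ge a$ by (1). Thus $\Delta(x^*)\le60\gamma(x^*)$.

The claim holds for all sufficiently small $\delta$. Indeed, take $x=x^\circ$, and obtain $u$ by rounding the pairs to multiples of $\delta$ and the other coordinates to nearest integers. Then $\|x^\circ-u\|_1\le3a+\frac14$, and the cost is at most $\Delta_0+2\|x^\circ-u\|_1$.

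It remains to pass from $\delta\le\frac12$ to $2\delta$. Let $(x,u)$ satisfy the claim for $\delta$, and put $m=4a$.

**Step 3: a sphere of possible roundings.** Call $\omega\in\Omega$ *odd* if $u_\omega/\delta$ is odd. The odd coordinates form a union of pairs.

Define a multigraph $H$ whose vertices are the odd pairs. For every $e$ with both $(e,1)$ and $(e,2)$ odd, join the pairs containing these two coordinates. This graph is bipartite with maximum degree at most two, so its components are paths and even cycles. We can therefore give the odd coordinates signs $\chi_\omega\in\{\pm1\}$ that are opposite within each pair and satisfy $\chi_{(e,1)}=\chi_{(e,2)}$ whenever both are defined. List the odd pairs as $\pi_1,\dots,\pi_N$, component by component, in order along each path or cycle.

For $z=(z_0,\dots,z_m)\in S^m$, divide $[0,N]$ into consecutive intervals of lengths $Nz_0^2,\dots,Nz_m^2$. Consider the step function equal to $\operatorname{sign}z_j$ on the $j$th interval, and let $\sigma_i(z)$ be its integral over $[i-1,i]$. Each $\sigma_i$ is continuous and odd, and $|\sigma_i|=1$ for all but at most $m$ indices.

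Let $\tau_i\in\{\pm1\}$ be the sign of $\sigma_i$, chosen arbitrarily if $\sigma_i=0$. The step function equals $\tau_i$ on a subinterval of $(i-1,i)$. So the sequence $\tau_1,\dots,\tau_N$ changes sign at most $m$ times.

For $\omega\in\pi_i$, put
$$\lambda_i=\max(0,\ \delta-|x_\omega-u_\omega|),\qquad d_\omega=\chi_\omega\sigma_i\lambda_i,\qquad h_\omega=\chi_\omega\tau_i\delta.$$
The value $\lambda_i$ is the same for both $\omega\in\pi_i$. Put $d_\omega=h_\omega=0$ at all other coordinates. Then $d=d(z)$ is continuous and odd. Both vectors $u\pm h$ lie in $([0,1]\cap2\delta\mathbb Z)^\Omega$, sum to $1$ on every pair, and are integral elsewhere.

We show that, for every $z$, the formula defining the cost satisfies
$$\tfrac12\sum_\pm\operatorname{cost}(x\pm d,\ u\pm h)\le\operatorname{cost}(x,u)+6m\delta.\tag{4}$$
We apply the identity $\frac12(|\xi+\eta|+|\xi-\eta|)=\max(|\xi|,|\eta|)$ term by term.

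For the term of $\Delta(u)$ indexed by $e$, we have $\xi=u_{(e,1)}-u_{(e,2)}$ and $\eta=h_{(e,1)}-h_{(e,2)}$.

- If neither coordinate is odd, then $\eta=0$.
- If exactly one is odd, then $|\xi|\ge\delta=|\eta|$.
- If both are odd, then $\eta=0$ unless the ends of the corresponding edge of $H$ have different $\tau$, in which case $|\eta|=2\delta$.

At most $2m$ edges have ends with different $\tau$. At most $m$ of them arise from consecutive pairs, and the closing edge of a cycle contributes only if $\tau$ changes sign within that cycle. Hence $\Delta(u)$ increases on average by at most $4m\delta$.

For the term of $\|x-u\|_1$ indexed by $\omega\in\pi_i$, we have $\xi=x_\omega-u_\omega$ and $|\eta|=\delta-|\sigma_i|\lambda_i\le\delta$. If $|\sigma_i|=1$, then $|\eta|=\min(\delta,|\xi|)\le|\xi|$. There are at most $2m$ other odd coordinates, so the average increase is at most $2m\delta$. This proves (4).

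**Step 4: one of the roundings is feasible.** Let $V$ be spanned by the vectors $\chi\cdot\mathbf 1_{\pi_i}$ with $\lambda_i>0$. Apply Lemma 7 to $d:S^m\to V$ and
$$K=\{v\in V:\ x+v\in Q\text{ and }x-v\in Q\}.$$
We rule out alternative (ii). Suppose $v=\theta d(z)\in K$ with $0\le\theta<1$.

The function $\theta\mapsto\Delta(x+\theta d)+\Delta(x-\theta d)$ is even and convex, so it is nondecreasing on $[0,1]$. Using (4) and $48a\delta\le24a$, we get
$$\Delta(x+v)+\Delta(x-v)\le2\big(\Delta_0+30a+\tfrac12\big).$$
By (3), $30(\gamma(x+v)+\gamma(x-v))\le120a+1$. Gains are integers, so
$$\gamma(x+v)+\gamma(x-v)\le4a=m.\tag{5}$$

Both points $x\pm v$ lie in the face $\Phi$, because their midpoint does. If $\omega\in\pi_i$ and $\lambda_i>0$, then
$$|x_\omega\pm v_\omega-u_\omega|\le\delta-\lambda_i+\theta\lambda_i<\delta.$$
As $\delta\le u_\omega\le1-\delta$, the coordinates $x_\omega\pm v_\omega$ are fractional. By Lemma 5(a) and (b), $\pi_i$ is still a block of both $x+v$ and $x-v$. Hence all vectors in $V$ are neutral for both points.

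The smallest face of $K$ containing $v$ has direction space $V\cap T(x+v)\cap T(x-v)$. By Lemma 6 and (5), its codimension in $V$ is at most $m$. This rules out (ii).

Therefore $d(z)\in K$ for some $z$. For this $z$, both points $x\pm d$ lie in $\Phi$, so $(x+d,u+h)$ and $(x-d,u-h)$ are $2\delta$-approximations. By (4), one of them has cost at most $\Delta_0+6a+\frac12+48a\delta$. This proves the claim and the proposition. ∎

## 5. Proofs of Theorems 1 and 2

**Theorem 9.** *Let $M_1,M_2$ be $k$-balanced matroids of rank $r$ on $E$. There are partitions $(J_1,\dots,J_k)$ and $(J'_1,\dots,J'_k)$ of $E$ into bases of $M_1$ and $M_2$ respectively, such that*
$$\sum_{i=1}^k|J_i\setminus J'_i|\le60\big(2r-\beta(M_1)-\beta(M_2)\big).$$

*Proof.* The left side counts the elements that receive different indices in the two partitions. We use induction on $k$. The case $k=1$ holds because $\beta\le r$.

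For $k\ge2$, take $C_1,C_2$ from Proposition 8 and put $M_i'=M_i\setminus C_i$. In $M_2'$, rename the elements of $C_1\setminus C_2$ bijectively as the elements of $C_2\setminus C_1$. Both matroids now have ground set $E\setminus C_1$. Apply the induction hypothesis, undo the renaming, and set $J_k=C_1$ and $J_k'=C_2$.

An element outside $C_1\triangle C_2$ receives different indices only if it did so in the smaller instance. The total is therefore at most
$$60\big(2r-\beta(M_1')-\beta(M_2')\big)+|C_1\triangle C_2|\le60\big(2r-\beta(M_1)-\beta(M_2)\big).\qquad∎$$

*Proof of Theorem 1.* Let $M_1=M$, and let $M_2$ be the partition matroid whose independent sets are the rainbow sets. Both are $n$-balanced. Each colour class is tight for $\mathbf 1/n$ in $M_2$, so $\beta(M_2)=n$. By Theorem 9, the rainbow independent sets $J_i\cap J_i'$ miss at most $60n$ elements. They extend to the partition $(J_1,\dots,J_n)$. ∎

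*Proof of Theorem 2.* Add the same $kr-|E|$ new elements to both matroids as coloops, and truncate each matroid to rank $r$. This does not change independence within $E$. In each matroid, the new elements complete a partition of $E$ into $k$ independent sets to a partition into $k$ bases. Apply Theorem 9 and take the sets $J_i\cap J_i'\cap E$. ∎

## 6. Covering: proof of Theorem 3

We may assume $n\ge3$. Put $s=\lceil120\sqrt n\rceil$ and $y=60n/s\le\sqrt n/2$. Then $y^2+y<n-1$ and $2y<s$.

Let $Y$ be an $s$-partitionable set with $|Y|\le60n$. By (F2) and submodularity, the sets $A\subseteq Y$ with $|A|=s\operatorname{rk}A$ are closed under union. Let $F(Y)$ be the span of the largest one. It has two properties:

- $\operatorname{rk}F(Y)\le y$, so every independent set has at most $y$ elements in $F(Y)$;
- $Y+f$ is $s$-partitionable for every $f\notin F(Y)$, by (F2).

**Stage 1: making the leftover partitionable.** We maintain a partition of $E$ into $n$ bases, together with disjoint sets $Z,Y_1,Y_2$ of *marked* elements. The unmarked part of each basis is rainbow. Each $Y_l$ is $s$-partitionable and satisfies $|Y_l|+|Z|\le60n$. Theorem 1 provides such a configuration with $Y_1=Y_2=\emptyset$.

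Suppose $e\in Z$ lies in the basis $J$. For each of the other $n-1$ bases $J'$, choose $f\in J'$ by (F4). Reject $J'$ if either of the following holds:

1. $J'$ contains an element of $F(Y_2)$ with the colour of $e$;
2. $f\in F(Y_1)$, and $f$ has the colour of some element of $J\cap F(Y_1)$.

Colour classes are independent. So the first rule rejects at most $y$ bases, and the second rejects at most $y^2$. Take a basis $J'$ that is not rejected, exchange $e$ with $f$, and unmark $e$.

If $J'-f+e$ now has a second unmarked element with the colour of $e$, that element lies outside $F(Y_2)$. Add it to $Y_2$. If $J-e+f$ has two unmarked elements of the same colour, then one of them is $f$, and at least one lies outside $F(Y_1)$. Add one such element to $Y_1$.

The invariants are preserved and $|Z|$ decreases. Continue until $Z=\emptyset$, and let $I_1,\dots,I_n$ be the unmarked parts of the bases.

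**Stage 2: balancing colours.** Suppose $Y\in\{Y_1,Y_2\}$ has more than $s$ elements of some colour $c$. Then some $I_i$ misses $c$. Let $I^0$ consist of the elements of $I_i$ that lie in $F(Y)$ or whose colour occurs at least $s$ times in $Y$. Since $|I^0|\le2y<s$, some $e\in Y$ of colour $c$ lies outside $\operatorname{span}I^0$.

Move $e$ from $Y$ to $I_i$. If this creates a circuit, the circuit contains an element $f\in I_i\setminus I^0$, and we move $f$ to $Y$. The set $Y$ remains $s$-partitionable and does not grow, while $\sum_c\max(0,|Y\cap B_c|-s)$ decreases.

Eventually both $Y_1$ and $Y_2$ have at most $s$ elements of each colour. By (F5), each is a union of $2s$ rainbow independent sets. Hence $n+4s$ rainbow independent sets cover $E$. Each extends to a rainbow basis, because every colour class is a basis. ∎

## 7. Packing: proof of Theorem 4

Let $n$ be large, and put
$$s=\lceil50n^{2/3}\ln n\rceil,\qquad p=s/n,\qquad m=n-2s,\qquad \Lambda=4n\ln n,$$
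$$q=\Big\lfloor\frac{s}{8\ln n}\Big\rfloor,\qquad w=\frac{sq}{20},\qquad L=\Big\lceil\frac{3\ln n}{p}\Big\rceil.$$
Then $q\sim6.25\,n^{2/3}$, $w\sim15.625\,n^{4/3}\ln n$ and $L\sim0.06\,n^{1/3}$. Consequently
$$w+\Lambda\le\frac{sq}{16},\qquad4(L+1)\le\frac q{12},\qquad\frac q4+14L\sqrt s\le s,\qquad40(L+1)n\ln n\le w.\tag{6}$$
We will find $m$ disjoint rainbow bases.

For a set $S$ of colours, write $E_S=\bigcup_{c\in S}B_c$. Every flat $F$ satisfies $|E_S\setminus F|\ge|S|(n-\operatorname{rk}F)$. Divide the colours into $q$ *groups*, each of size at least $4\ln n/p$.

### The reservoir

**Lemma 10.** *There is a set $R\subseteq E$ such that:*

(a) *$\frac p2|A|-\Lambda\le|R\cap A|\le2p|A|+\Lambda$ whenever $A=E_S\setminus F$ for a colour set $S$ and a flat $F$;*

(b) *$R\cap E_\Sigma$ spans $M$ for every group $\Sigma$.*

*Proof.* Include each element in $R$ independently with probability $p$. Markov's inequality applied to $e^{\pm|R\cap A|}$ shows that each inequality in (a) fails with probability at most $e^{-\Lambda}$. There are at most $2^n(n^2+1)^n=o(e^{\Lambda})$ pairs $(S,F)$.

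For (b), expose the colours of $\Sigma$ one at a time. If the current span has corank $j$, the next colour contains $j$ elements independent modulo that span. So the corank drops by at least $pj$ in expectation. The final expected corank is at most $n(1-p)^{|\Sigma|}\le n^{-3}$. A union bound completes the proof. ∎

Fix such an $R$. A *state* is an $m$-tuple $\mathcal I=(I_1,\dots,I_m)$ of disjoint rainbow independent sets. The elements of these sets are *used*. The *size* of a state is the number of used elements, and its *load* is the number of used elements of $R$.

**Lemma 11.** *There is a state of load $0$ and size at least $mn-5n\ln n$.*

*Proof.* Let $X\subseteq E\setminus R$ be a largest set that is $m$-partitionable in $M$ and has at most $m$ elements of each colour. By (F2) and (F3), there are a flat $F$ and a colour set $S$ with
$$|X|\ge m\operatorname{rk}F+m(n-|S|)+|(E_S\setminus F)\setminus R|.$$
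By Lemma 10(a), the last term is at least
$$\tfrac mn|S|(n-\operatorname{rk}F)-\Lambda\ge m(|S|-\operatorname{rk}F)-\Lambda.$$
Thus $|X|\ge mn-\Lambda$. Now apply Theorem 2 on $X$, with $k=m$, to $M$ and the colour partition matroid. ∎

### Moves

A *move at $i$* has two parts.

1. Exchange at most three elements of $I_i$ for unused elements, obtaining a rainbow independent set $I'$ with the same span.
2. Add an element $e\notin\operatorname{span}I_i$ whose colour is missing from $I'$. If $e$ belongs to another set of the state, remove it from that set.

The move is *successful* if $e$ was unused. A successful move increases the size by one, and any other move preserves it. Every move increases the load by at most four.

**Lemma 12.** *Suppose a state has load at most $w$ and admits no successful move. Let $I$ be one of its sets that is not a basis. Then there is a set $S$ of at least $n-q/4$ colours such that every element of $E_S\setminus\operatorname{span}I$ can be added to $I$ by a move. In particular, all unused elements of $E_S$ lie in $\operatorname{span}I$.*

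*Proof.* Let $c_0$ be a colour missing from $I$. We construct $\emptyset=T_0\subseteq T_1\subseteq T_2\subseteq T_3\subseteq I$. Let $S_j$ consist of $c_0$ and the colours of $T_j$. We maintain the following property.

> For each $c\in S_j$, some rainbow independent set missing $c$ is obtained from $I$ by exchanging at most $j$ elements of $T_j$ for equally many unused elements of $\operatorname{span}T_j$.

This is clear for $j=0$. Suppose it holds for some $j\le2$. As no move is successful, the set $U_j$ of unused elements of $E_{S_j}$ lies in $\operatorname{span}I$. Let $T_{j+1}$ be the smallest subset of $I$ that contains $T_j$ and spans $U_j$.

For $v\in T_{j+1}\setminus T_j$, some $b\in U_j$ lies outside $\operatorname{span}(I-v)$. Let $I'$ be the set given by the property for the colour of $b$. Then $\operatorname{span}(I'-v)=\operatorname{span}(I-v)$. So $I'-v+b$ is rainbow and independent, and it misses the colour of $v$. This proves the property for $j+1$.

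At least $n-m=2s$ elements of colour $c_0$ are unused, so $|T_1|\ge2s$. For $j=1,2$, every element of $E_{S_j}\setminus\operatorname{span}T_{j+1}$ is used. Lemma 10(a) and (6) give
$$|T_j|\,(n-|T_{j+1}|)\le2(w+\Lambda)/p\le nq/8.$$
Hence $|T_2|\ge n/2$, and then $|T_3|\ge n-q/4$. Take $S=S_3$. ∎

### Augmentation

**Lemma 13.** *If a state has size less than $mn$ and load at most $w-8(L+1)$, then some sequence of at most $2L+2$ moves increases its size.*

*Proof.* Suppose not. Then Lemma 12 applies to every state reachable in at most $2L+1$ moves.

A *fan of length $t$ and width $x$* from a state $\mathcal I$ consists of a set $D$ of $t$ indices, an index $j\notin D$, a set $X\subseteq I_j$ of size $x$, and a state $\mathcal I^f$ for each $f\in X$. We require that $\mathcal I^f$ is obtained from $\mathcal I$ by $t$ moves, and that:

- $I_j^f=I_j-f$;
- $I_i^f=I_i$ for $i\notin D\cup\{j\}$;
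- $|I_i\setminus I_i^f|\le4$ and $|I_i^f\setminus I_i|\le4$ for $i\in D$.

If $x$ elements of one set can each be added by a move to the same other set, these moves form a fan of length $1$ and width $x$. Call a state *rich* if this is possible with $x\ge\sqrt s$. We choose a base state $\mathcal I$ and an initial fan of length $1$ as follows.

- **Case A.** Some state reachable in at most $L$ moves is rich. Let $\mathcal I$ be that state, and take a fan of width at least $\sqrt s$.
- **Case B.** Otherwise, let $\mathcal I$ be the original state. Lemma 12 gives a fan of width at least $1$.

Consider a fan from $\mathcal I$ of length $t\le L$ and width $x\ge1$, with $x\ge\sqrt s$ in Case A. We will construct a fan of length $t+1$ and width at least $(1+p)x$. Since $(1+p)^L>n$, repeating this gives a contradiction.

*Candidates for the next step.* For each colour $c$, there is an injection $\phi_c:X\to B_c$ with $\phi_c(f)\notin\operatorname{span}(I_j-f)$. This follows from Hall's theorem: for nonempty $X'\subseteq X$, the flat
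$$\bigcap_{f\in X'}\operatorname{span}(I_j-f)=\operatorname{span}(I_j\setminus X')$$
misses at least $|X'|$ elements of $B_c$.

Let $S_f$ be the colour set given by Lemma 12 for the $j$th set of $\mathcal I^f$. Put
$$Y=\{\phi_c(f):f\in X,\ c\in S_f\}.$$
Each $e\in Y$ comes from a unique $f=f(e)$, and $|Y|\ge x(n-q/4)$. In $\mathcal I^{f(e)}$, the element $e$ can be added by a move at $j$. This move is not successful, so $e\in I_i^{f(e)}$ for some $i\ne j$. Partition $Y$ into sets $Y_i$ according to this index.

*Few candidates lie in previously visited sets.* We claim that
$$|Y_i|\le14x\sqrt s\qquad\text{for every }i\in D.\tag{7}$$
In Case B, no $\mathcal I^f$ is rich. Each $f$ therefore contributes fewer than $\sqrt s$ elements to $Y_i$, and (7) follows.

In Case A, at most $4x$ elements of $Y_i$ lie outside $I_i$. Since $x\ge\sqrt s$, it suffices to prove $|Y_i\cap I_i|\le10s$.

Let $U$ be the set of elements unused in $\mathcal I$. Take $e\in Y_i\cap I_i$, write $f=f(e)$, and make the move in $\mathcal I^f$ that adds $e$ to the $j$th set. The resulting state is within $2L+1$ moves of the original one. Its $i$th set is $I_i^f-e$, which is not a basis, and it uses at most $4(L+1)$ elements of $U$. By Lemma 12 and (6),
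$$U\cap B_c\subseteq\operatorname{span}(I_i^f-e)$$
for all but at most $q/3$ colours $c$.

At most $w/s=q/20$ groups contain more than $s$ elements of $R\setminus U$. So, by Lemma 10(b), for at least $q/2$ groups $\Sigma$ the flat $\operatorname{span}(U\cap E_\Sigma)$ has rank at least $n-s$ and lies in $\operatorname{span}(I_i^f-e)$. Averaging over the groups gives one flat $F$, of rank at least $n-s$, such that
$$F\subseteq\operatorname{span}(I_i^{f(e)}-e)\tag{8}$$
for at least half of the elements $e\in Y_i\cap I_i$.

For $l=1,\dots,5$, let $K_l$ be a maximal subset of $I_i\setminus(K_1\cup\dots\cup K_{l-1})$ that is independent modulo $F$. Then $|K_l|\le s$. Suppose that $e\in Y_i\cap I_i$ satisfies (8) and lies in none of these five sets. By maximality, $e\in\operatorname{span}(K_l\cup F)$ for every $l$. Since $I_i^{f(e)}$ omits at most four elements of $I_i$, some $K_l$ is contained in $I_i^{f(e)}-e$. Together with (8), this gives $e\in\operatorname{span}(I_i^{f(e)}-e)$, contradicting independence.

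Thus at most $5s$ elements satisfy (8). Hence $|Y_i\cap I_i|\le10s$, which proves (7).

*The next fan.* By (6) and (7), at least $x(n-s)$ elements of $Y$ lie in sets $Y_i$ with $i\notin D\cup\{j\}$. Some such index $j'$ therefore has
$$|Y_{j'}|\ge x(n-s)/m\ge(1+p)x.$$
For each $e\in Y_{j'}$, make the move in $\mathcal I^{f(e)}$ that adds $e$ to the $j$th set. Compared with $I_j$, that set has lost at most four elements and gained at most four. These states form the required fan, with data $D\cup\{j\}$, $j'$ and $Y_{j'}$. ∎

To prove Theorem 4, start from the state in Lemma 11 and apply Lemma 13 repeatedly. At most $5n\ln n$ applications are needed, and each raises the load by at most $8(L+1)$. By the last inequality in (6), the load hypothesis holds every time. The process ends with a state of size $mn$, which consists of $m=n-O(n^{2/3}\log n)$ disjoint rainbow bases. ∎
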